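# Routing with Congestion Two in $H$-minor-free Graphs

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that, in every graph excluding a $t$-vertex graph $H$ as a minor, a $2^{-O(t)}$ fraction of any fractional routing of terminal pairs can be routed integrally with congestion 2. This proves a conjecture of [*Chekuri, Naves & Shepherd, ICALP, 2013*]. The result also holds for vertex capacities, where to our knowledge no constant bound was known even for planar graphs. Without congestion, we show that the worst integrality gap on the subgraphs of an $H$-minor-free graph is linear in the order of its largest grid minor.

The second result uses the linear grid theorem of [*Gorsky, Stamoulis, Thilikos & Wiederrecht, SODA, 2026*]. Our main new ingredient is a decomposition of weighted $H$-minor-free graphs into highly linked pieces that avoids the usual logarithmic loss. For fixed $H$, both routing results come with polynomial-time algorithms.

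## 1 Introduction

Connecting prescribed pairs of vertices by disjoint paths is a basic problem of both graph minor theory and combinatorial optimisation. In **Maximum Edge-Disjoint Paths** we are given an undirected graph $G$, positive integer capacities on its edges, and a list of terminal pairs $s_it_i$. The task is to select as many pairs as possible and to join each by a path without exceeding the capacities. In **Maximum Node-Disjoint Paths** the capacities are on the vertices. A routing has *congestion* $q$ if it exceeds the capacities by a factor of at most $q$.

The standard upper bound is the *flow relaxation*, in which each pair may send up to one unit of fractional flow. We denote its value by $\mathsf{LP}$. The ratio between $\mathsf{LP}$ and the size of a largest routing is the *integrality gap*.

### 1.1 The flow relaxation and grids

Garg, Vazirani, and Yannakakis [GVY97] observed that a wall of order $k$ has gap $\Omega(k)$. The obstruction is topological and disappears once congestion 2 is allowed. For general graphs, the gap with congestion 2 is polylogarithmic in the edge version [CL16], and the same holds with constant congestion in the node version [CE13]. No constant congestion makes the gap bounded [ACG+10].

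Planar graphs behave better. Chekuri, Khanna, and Shepherd [CKS09a] proved a constant gap for the edge version with congestion 4, and Séguin-Charbonneau and Shepherd [SS11] lowered the congestion to 2. Chekuri, Naves, and Shepherd [CNS13] obtained constant gap and constant congestion for graphs of bounded treewidth and for bounded-order clique-sums of graphs of bounded genus. They conjectured a positive answer to the following question (see also [EMPR16]).

> *Does every proper minor-closed class have constant integrality gap for Maximum Edge-Disjoint Paths with constant congestion, and in fact with congestion 2?*

A companion conjecture, recorded in [EMPR16], states that the gap without congestion is $O(r)$ on graphs of treewidth $r$. The known bounds are $O(r\log n)$ [CKS09b] and $O(r^3)$ [EMPR16].

Throughout, $t:=|V(H)|$. Every $H$-minor-free graph is $K_t$-minor-free, so we assume that $H=K_t$ and $t\ge4$.

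### 1.2 Combinatorial results

We answer the question positively for both kinds of capacities.

**Theorem 1.1.** In every edge- or vertex-capacitated instance on a $K_t$-minor-free graph, at least $2^{-O(t)}\cdot\mathsf{LP}$ pairs can be routed with congestion 2.

Walls show that congestion 2 is best possible. By [ACG+10], the theorem covers every minor-closed class for which such a statement can hold.

**Excluding a grid.** Without congestion, grids are the only obstruction, up to a factor depending on $t$.

**Theorem 1.2.** Let $G$ be a $K_t$-minor-free graph whose largest grid minor is the $(k\times k)$-grid. In every edge- or vertex-capacitated instance on $G$, at least $2^{-O(t)}\cdot\mathsf{LP}/k$ pairs can be routed without congestion. Conversely, some subgraph of $G$ carries an instance with gap $\Omega(k)$.

The order of a grid minor is at most the treewidth plus one. Hence the companion conjecture holds in every proper minor-closed class.

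**Decomposing without a logarithm.** Let the vertices have capacities $c$ and weights $x$. A connected vertex set $C$ is *$\alpha$-solid* if, for every $Y\subseteq C$ with $c(Y)\le\alpha x(C)$, some component of $C-Y$ has weight more than $x(C)/2$.

Recursive bisection splits any graph into solid pieces, but it pays at each of logarithmically many levels. This is the source of a logarithmic loss in the well-linked decompositions of [CKS05]. An excluded minor removes that loss.

**Theorem 1.3.** For all $t\ge4$ and $0<\varepsilon\le1/2$ there is an $\alpha=\varepsilon^{O(t)}$ with the following property. Let $G$ be $K_t$-minor-free, with positive vertex capacities $c$ and non-negative vertex weights $x$ of total $w$. Then there is a set $X$ with $c(X)\le\varepsilon w$ such that the components of $G-X$ that are not $\alpha$-solid have total weight at most $\varepsilon w$.

### 1.3 Approximation algorithms

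Our proofs are constructive.

**Theorem 1.4.** The routing of Theorem 1.1 can be found in polynomial time. The routing of Theorem 1.2 can be found in time $2^{\mathrm{poly}(t)}$ times a polynomial in the input size.

In particular, both problems have constant-factor approximation algorithms with congestion 2 on every proper minor-closed class.

**Future directions.** Our bounds are exponential in $t$. The exponential enters only through Theorem 1.3, and we do not know whether it can be replaced by a polynomial. We treat neither pairs with different profits nor the companion conjecture for general graphs.

**Related work.** Demaine and Hajiaghayi [DH08] proved that treewidth and the largest grid minor are linearly related on $H$-minor-free graphs. Gorsky, Stamoulis, Thilikos, and Wiederrecht [GSTW26] made the dependence on $t$ polynomial. Marx, Pilipczuk, and Węgrzycki [MPW26] proved a vertex-weighted version, in which grids are replaced by two mutually intersecting families of connected sets. Our crossbars are a weaker structure of that kind, but they are attached to the terminals.

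Several of our steps have known ancestors.

- Decomposing first and then routing through a crossbar is the framework of [CKS05].
- Peeling off minimal sparse sets was used for planar graphs in [CKS09a].
- Bounding the number of rounds by a $K_{t,t}$-minor goes back to the low-diameter decompositions of Klein, Plotkin, and Rao [KPR93].
- Forcing two linkages to intersect densely is an idea of Diestel, Jensen, Gorbunov, and Thomassen [DJGT99]. Reed and Wood [RW12] take such linkages between subpaths of a single path.
- Our rerouting step is the stable-matching argument of [CHR03], which is related to Pym's linkage theorem.

### 1.4 Sketch of our proof

The strategy of [GSTW26] is to cut at linear cost until a grid of linear order appears, and to let the excluded minor bound the number of cuts. In their proof, each cut lowers the genus of a surface. Our argument has a similar shape but concerns a fractional routing, with costs measured against the flow in the current piece.

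For Theorem 1.2 we use the main result of [GSTW26] directly. For Theorem 1.1 the grid would have to respect capacities and be linked to the terminals, so we prove a substitute in Section 5. It returns either a cheap balanced separator or a crossbar that routes a constant fraction of the flow.

It remains to control the total cost of the separators. In place of the genus, our measure of progress is a growing minor model. In each round we peel off minimal sets with a cheap boundary and a connected complement. By minimality, most pieces produced later remain adjacent to that complement. If much weight survived $2t$ rounds, we would obtain a $K_{t,t}$-minor.

## 2 Preliminaries

We identify vertex sets with the subgraphs they induce. For $S\subseteq K\subseteq V(G)$, let $N_K(S)$ be the set of vertices of $K\setminus S$ with a neighbour in $S$. Note that $K_{t,t}$ contains $K_t$ as a minor. We freely use maximum flows and submodular minimisation.

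**Instances.** It suffices to treat vertex capacities. Given edge capacities, subdivide each edge and move its capacity to the new vertex. Give each original vertex a capacity equal to the number of pairs. As $t\ge4$, this creates no $K_t$-minor.

So let $c\colon V(G)\to\mathbb Z_{\ge1}$. We may assume that no capacity exceeds the number of pairs. Pairs may share terminals, and $s_i\neq t_i$.

**Flows.** A *flow* is a family of walks with non-negative weights, and its *value* is their total weight. A walk is *emitted* by its first vertex and *absorbed* by its last. The *load* of a vertex is the weight of the walks containing it.

A *fractional routing* $f$ is a flow with loads at most $c$ whose walks are paths between terminal pairs, each pair receiving weight at most 1. We write $|f|$ for its value. One of value $\mathsf{LP}$ can be computed in polynomial time.

The *weight* $x(v)$ of a vertex is the weight of the paths of $f$ with an end at $v$. Thus $x\le c$ and
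$$w:=x(V(G))=2|f|.$$

**Rank.** Fix $0<\beta\le1/2$. The *rank* $\mathrm{rk}(U)$ of a vertex set $U$ is the maximum value of a flow that is emitted by $U$, has loads at most $c$, and lets each vertex $v$ absorb at most $\beta x(v)$. Rank is monotone and subadditive.

Let $R(U,Y)$ be the union of the components of $G-Y$ that meet $U$. The max-flow min-cut theorem gives
$$\mathrm{rk}(U)=\min_{Y\subseteq V(G)}\big(c(Y)+\beta\,x(R(U,Y))\big).\tag{1}$$

**The blow-up.** The graph $G^\bullet$ arises by replacing each vertex $v$ with a clique of $c(v)$ *copies* and joining all copies of adjacent vertices. For each pair $s_it_i$ we add two *ports*, one adjacent to all copies of $s_i$ and one adjacent to all copies of $t_i$.

A family of paths that respects the capacities lifts to disjoint paths in $G^\bullet$. Conversely, disjoint connected subgraphs of $G^\bullet$, each containing both ports of a pair, give a routing without congestion.

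**Grids and connectivity.** We use two external results.

**Proposition 2.1** (Gorsky, Stamoulis, Thilikos, and Wiederrecht [GSTW26]). A $K_t$-minor-free graph without a $(k\times k)$-grid minor has treewidth $O(t^2k+t^{2304})$. A tree-decomposition of width $\mathrm{poly}(t)\cdot k$ can be computed in time $2^{\mathrm{poly}(t)}\mathrm{poly}(n)$.

**Proposition 2.2** (Mader [Mad72]). For every positive integer $\kappa$, every graph of average degree at least $4\kappa$ has a $\kappa$-connected subgraph.

The standard proof of Proposition 2.2 repeatedly passes to one side of a small separation, and it runs in polynomial time.

## 3 Decomposing $H$-minor-free graphs without a logarithmic loss

We prove Theorem 1.3 in a form suited to algorithms. In this section, $x$ is any non-negative weight function, with total $w$.

An *$\alpha$-cutter* is a procedure that receives a connected set $C$ of positive weight. It either *accepts* $C$, or returns a set $Y\subseteq C$ with $c(Y)\le\alpha x(C)$ such that every component of $C-Y$ has weight at most $x(C)/2$.

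Our parameters are
$$\gamma:=\frac{\varepsilon}{6},\qquad \mu:=\frac{\gamma}{2t\,4^t},\qquad h:=\lceil\log_2(1/\mu)\rceil,\qquad \alpha:=\frac{\gamma^{2t+1}}{2th}.$$

**Theorem 3.1.** Let $G$ be $K_t$-minor-free. In polynomial time, and with polynomially many calls to any $\alpha$-cutter, one can find a set $X$ with $c(X)\le\varepsilon w$ such that the components of $G-X$ not accepted by the cutter have total weight at most $\varepsilon w$.

Theorem 1.3 follows by using the cutter that accepts exactly the $\alpha$-solid sets.

### 3.1 Peeling off a sparse set

Let $K$ be connected and let $\eta>0$. Call $S\subseteq K$ *$\eta$-sparse in $K$* if $x(S)>0$ and $c(N_K(S))\le\eta x(S)$.

**Lemma 3.2.** If $x(K)>0$, one can find in polynomial time an $\eta$-sparse set $S$ and a vertex $v\in S$ such that

1. $K\setminus S$ is connected or empty, and
2. no subset of $S\setminus\{v\}$ is $\eta$-sparse in $K$.

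*Proof.* Start with $S=K$. Choose $v\in S$ so that $(K\setminus S)\cup\{v\}$ is connected. If (2) holds, stop.

Otherwise, let $U\subseteq S\setminus\{v\}$ be sparse, and let $B$ be the component of $K-U$ containing $(K\setminus S)\cup\{v\}$. The set $S':=K\setminus B$ satisfies
$$U\subseteq S'\subseteq S\setminus\{v\}\qquad\text{and}\qquad N_K(S')\subseteq N_K(U).$$
So $S'$ is sparse, has a connected complement, and is smaller than $S$. Repeat with $S'$.

To test (2), consider each $u\in S\setminus\{v\}$ of positive weight. Minimise the submodular function $c(N_K(U))-\eta x(U)$ over the sets $U$ with $u\in U\subseteq S\setminus\{v\}$. ∎

### 3.2 Bounding the number of rounds

*Proof of Theorem 3.1.* We grow $X$ from the empty set. Each component of $G-X$ is *active*, *accepted*, or *discarded*. Components are active when they are created, except that those of weight zero are discarded at once. Only active components are ever cut.

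For $i=1,\dots,2t$, round $i$ consists of three steps.

1. *Peeling.* While some active component $K$ is not contained in a part of round $i$, apply Lemma 3.2 to $K$ with $\eta=\gamma^i$. Declare the resulting set $S$ a *part* of round $i$, with *base* $K\setminus S$ and *special vertex* $v$. Add $N_K(S)$ to $X$.
2. *Cutting.* While a part $S$ of round $i$ contains an active component $C$ with $x(C)>\mu x(S)$, call the cutter on $C$. Either mark $C$ as accepted, or add the returned set to $X$.
3. *Discarding.* In each part of round $i$, discard the active component containing its special vertex, if there is one.

**The cost.** The parts of one round are disjoint, so peeling in round $i$ costs at most $\gamma^iw$. During one cutting step, each vertex lies in at most $h$ of the sets that are cut, because their weights halve. That step therefore costs at most $h\alpha w$.

It follows that the vertices added to $X$ after the peeling step of round $i$ have total capacity at most
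$$\sum_{j=i+1}^{2t}\gamma^jw+2th\alpha w=\sum_{j=i+1}^{2t+1}\gamma^jw\le2\gamma^{i+1}w.\tag{2}$$
The same calculation with $i=0$ gives $c(X)\le2\gamma w\le\varepsilon w$. The discarded components have total weight at most $2t\mu w\le\gamma w$.

**Most survivors touch many bases.** A *survivor* is a component that is active after the last round. In each round it lies in one part and avoids the special vertex of that part. We say that it *misses* round $i$ if it has no neighbour in the base of its part of round $i$.

Fix a part $S$ of round $i$, peeled from $K$, and let $U$ be the union of the survivors in $S$ that miss round $i$. All neighbours of $U$ lie in $X$, and none lies in $K\setminus S$. Hence $N_K(U)\subseteq X\cap S$. By the second conclusion of Lemma 3.2, the set $U$ is not $\gamma^i$-sparse in $K$. Therefore
$$\gamma^ix(U)\le c(X\cap S).$$

Every vertex of $X\cap S$ was added after the peeling step of round $i$. Summing over the parts and using (2), the survivors that miss round $i$ have total weight at most $2\gamma w$. Consequently, the survivors that miss more than $t$ rounds have total weight at most
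$$\frac{2t\cdot2\gamma w}{t}=4\gamma w.$$

**Few survivors touch many bases.** Fix a part $S_{2t}$ of the last round. Let $S_1\supseteq\dots\supseteq S_{2t}$ be the parts containing it, and put $S_0:=V(G)$. The base of $S_i$ lies in $S_{i-1}\setminus S_i$. So these $2t$ bases are pairwise disjoint and disjoint from $S_{2t}$, and each is connected or empty.

If $t$ survivors in $S_{2t}$ were adjacent to the same $t$ bases, then $G$ would have a $K_{t,t}$-minor. Hence $S_{2t}$ contains fewer than $t\binom{2t}{t}\le t4^t$ survivors that miss at most $t$ rounds. Each has weight at most $\mu x(S_{2t})$. Over all parts of the last round, such survivors have total weight at most $\gamma w$.

Altogether, the components that were not accepted have weight at most $\gamma w+4\gamma w+\gamma w=\varepsilon w$. ∎

## 4 Linking terminals to a set of sinks

In this section and the next, $f$ is a non-zero fractional routing, with weights $x$ of total $w$.

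### 4.1 Selecting pairs

We need to link *both* terminals of many pairs to given sinks. The next lemma shows that, when this fails, many pairs can be routed directly.

Let $Z\subseteq V(G^\bullet)$ be a set of copies. A flow in $G$ *feeds* $Z$ if the following conditions hold.

- Every walk is assigned to an element of $Z$ that is a copy of its first vertex.
- Every element of $Z$ is assigned weight at most 1.
- Every vertex $v$ has load at most $3c(v)$ and absorbs at most $x(v)/2$.

**Lemma 4.1.** Suppose a flow of value $\rho$ feeds $Z$. One can find in polynomial time either

1. a routing of at least $\rho/25$ pairs without congestion, or
2. a set $I$ of at least $\rho/25$ pairs, and $2|I|$ disjoint paths in $G^\bullet$ from their ports to $Z$.

*Proof.* For $A\subseteq V(G^\bullet)$, let $\partial A$ consist of the vertices of $A$ that belong to $Z$ or have a neighbour outside $A$. The function $|\partial A|$ is submodular. By Menger's theorem, the maximum number of disjoint paths from a set $T$ to $Z$ equals $\min\{|\partial A|:T\subseteq A\}$.

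We first show that
$$|\partial A|\ge\rho/5\quad\text{whenever $A$ contains a port of every pair.}\tag{3}$$

Consider a walk $W$ of the feeding flow, of weight $g$ and absorbed at $u$, and a path $F$ of $f$ with an end at $u$. Give the set $W\cup F$ weight $g\,f(F)/x(u)$. These connected sets have total weight $\rho$. Each end $u$ of $F$ absorbs at most $x(u)/2$, so the sets using $F$ have total weight at most $f(F)$. Hence every vertex $v$ has load at most $4c(v)$.

Lift each set to $G^\bullet$ by choosing a uniformly random copy of each of its vertices. Add the element of $Z$ to which $W$ is assigned, and the two ports of the pair of $F$. Every vertex of $G^\bullet$ now has expected load at most 5. Each lifted set is connected and meets both $A$ and $Z$, so it meets $\partial A$. This proves (3).

Now greedily choose an inclusion-maximal set $I$ of pairs whose ports can be linked disjointly to $Z$. Let $T$ be the set of these ports, and put $p:=2|I|$. We may assume that $|I|<\rho/25$. Let $A_0$ be the unique maximal set containing $T$ with $|\partial A_0|=p$. Every proper superset of $A_0$ has boundary of size at least $p+1$.

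Consider a pair $i$ with no port in $A_0$. By the maximality of $I$, some set containing $T$ and both ports of $i$ has boundary of size at most $p+1$. By submodularity, so does its union with $A_0$. Let $A_i$ be the maximal set that contains $A_0$ and both ports of $i$ and has $|\partial A_i|=p+1$.

If $A_i\cap A_j\neq A_0$, then submodularity gives $|\partial(A_i\cup A_j)|\le p+1$, and hence $A_i=A_j$. So the distinct sets among the $A_i\setminus A_0$ are pairwise disjoint. Let $q$ be their number.

The union of $A_0$ and all the $A_i$ contains a port of every pair. By submodularity, its boundary has size at most $p+q$. Thus (3) yields $p+q\ge\rho/5$, and so
$$q-p\ge\rho/5-2p>\rho/25.$$

A vertex of $\partial A_0\setminus\partial A_i$ has a neighbour outside $A_0$, and all such neighbours lie in $A_i\setminus A_0$. For a given vertex, this happens for at most one of the $q$ sets. So at least $q-p$ of the sets satisfy $\partial A_0\subseteq\partial A_i$.

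For such a set, exactly one vertex of $A_i\setminus A_0$ lies in $\partial A_i$. A component of $A_i\setminus A_0$ avoiding that vertex could be added to $A_0$ without enlarging its boundary, contrary to maximality. Hence $A_i\setminus A_0$ is connected. These disjoint connected sets each contain both ports of a pair, which gives outcome 1. ∎

### 4.2 Dealing with vertices of high rank

The following is a vertex-capacitated analogue of the routing through a single vertex in [CKS06].

**Corollary 4.2.** For every vertex $v$, one can route at least $\mathrm{rk}(v)/25$ pairs without congestion in polynomial time.

*Proof.* Let $Z$ be the set of all copies of $v$. Since $\mathrm{rk}(v)\le c(v)$, a flow attaining $\mathrm{rk}(v)$ feeds $Z$ when it is divided evenly among the copies. Apply Lemma 4.1. In outcome 2, join the two paths of each pair by an edge of the clique $Z$. ∎

**Lemma 4.3.** Given a tree-decomposition of $G$ of width $r$, one can find in polynomial time either

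1. a routing of at least $\beta w/(50(r+1))$ pairs without congestion, or
2. a set $Y$ with $c(Y)\le\beta w$ such that every component of $G-Y$ has weight at most $w/2$.

*Proof.* Choose a bag $B$ such that every component of $G-B$ has weight at most $w/2$. If $\mathrm{rk}(B)>\beta w/2$, then some vertex of $B$ has rank at least $\beta w/(2(r+1))$, and Corollary 4.2 applies.

Otherwise, let $Y$ attain the minimum in (1) for $B$. The components of $G-Y$ that meet $B$ have total weight at most $w/2$. Every other component lies in a component of $G-B$. ∎

## 5 Finding cuts or crossbars

We now remove the dependence on the treewidth from Lemma 4.3, at the price of congestion 2.

### 5.1 Routing through a crossbar

The rows and columns of a grid are replaced by two families of paths that intersect densely.

**Lemma 5.1.** Let $D\ge2$ and $\ell\ge200D^2$ be integers. Let $\mathcal P$ and $\mathcal Q$ be families of $\ell$ paths each, such that each family respects the capacities. Suppose that

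- at least $8\ell^2/D$ of the pairs $(P,Q)\in\mathcal P\times\mathcal Q$ intersect, and
- some flow with loads at most $2c$, in which each vertex $v$ absorbs at most $x(v)/2$, sends one unit from the first vertex of $P$ for each $P\in\mathcal P$.

Then $\Omega(\ell/D^2)$ pairs can be routed with congestion 2 in polynomial time.

*Proof.* Let $\kappa:=\lceil\ell/D\rceil$. The bipartite intersection graph of $\mathcal P$ and $\mathcal Q$ has average degree at least $8\ell/D\ge4\kappa$. By Proposition 2.2, it has a $\kappa$-connected subgraph $J$. Its sides $\mathcal P_0$ and $\mathcal Q_0$ each have at least $\kappa$ elements.

Assign to each $P\in\mathcal P_0$ a neighbour $q(P)$ in $J$, so that every element of $\mathcal Q_0$ is used at most $D$ times. This can be done greedily, since all degrees are at least $\kappa$ and $\kappa D\ge\ell$.

**Linking the terminals.** Lift $\mathcal P_0$ to disjoint paths in $G^\bullet$. On each lifted path $P$, choose a copy $z(P)$ of a vertex of $q(P)$. Let $Z$ be the set of these copies.

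Send one unit from each $z(P)$ back along $P$ to its first vertex, and continue along the given flow. The resulting flow has value at least $\kappa$ and feeds $Z$. Apply Lemma 4.1. In outcome 1 we are done. Otherwise, keep $n_0:=\lfloor\kappa/25\rfloor$ of the pairs, together with the family $\mathcal R$ of $2n_0$ disjoint paths from their ports to $Z$.

**Rerouting.** On each path of $\mathcal R$, place a token at its first vertex that lies on a path of $\mathcal P_0$. Whenever two tokens lie on the same $P\in\mathcal P_0$, take the one farther from $z(P)$ along $P$, breaking ties arbitrarily. Advance it along its own path of $\mathcal R$ to the next vertex on a path of $\mathcal P_0$.

A token at the end of its path sits at some $z(P)$, so it is never asked to advance. The process therefore stops, with the tokens on distinct paths of $\mathcal P_0$. Call these paths *consumed*.

Once a path $P$ holds a token, it always holds one, and the least distance from $z(P)$ to a token on $P$ never increases. So every vertex of $P$ that a token has left is at least as far from $z(P)$ as the final token on $P$.

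Truncate each path of $\mathcal R$ at its token, and continue along the consumed path $P$ to $z(P)$. By the previous paragraph, the resulting paths $\mathcal R'$ are pairwise disjoint and avoid all unconsumed paths of $\mathcal P_0$. In $G$, each of them ends on a path $q(P)\in\mathcal Q_0$, which we call its *entrance*. Every element of $\mathcal Q_0$ is the entrance of at most $D$ paths of $\mathcal R'$.

**Connecting the entrances.** Greedily select $n_1:=\lfloor n_0/(2D)\rfloor$ pairs so that different pairs have no entrance in common. One pair at a time, join its two entrances by a path in $J$. This path must avoid the consumed elements, the entrances of the other selected pairs, and the paths chosen earlier. If the two entrances coincide, take the trivial path.

We claim that at most $4D$ internal vertices are needed each time. Inductively, the number of vertices to be avoided is at most
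$$2n_0+(4D+2)n_1\le\frac{2\kappa}{25}+\frac{\kappa}{10}<\frac\kappa2.$$
So at least $\kappa/2$ internally disjoint paths between the entrances are available. Since $|V(J)|\le2\ell$, one of them has at most $4\ell/\kappa\le4D$ internal vertices.

For each selected pair, take its two paths of $\mathcal R'$ and the members of its path in $J$. Their union in $G$ connects the pair. No path is used for two different pairs. The family $\mathcal R'$ together with the unconsumed paths of $\mathcal P_0$ respects the capacities, and so does $\mathcal Q_0$. We have thus routed $n_1=\Omega(\ell/D^2)$ pairs with congestion 2. ∎

### 5.2 Constructing a crossbar

**Theorem 5.2.** Let $G$ be connected and $K_t$-minor-free. One can find in polynomial time either

1. a routing of $\Omega(\beta w/t^9)$ pairs with congestion 2, or
2. a set $Y$ with $c(Y)\le\beta w$ such that every component of $G-Y$ has weight at most $\left(1-\frac1{40t}\right)w$.

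*Proof.* Put $\sigma:=\beta w/(10t)$ and $m:=\lfloor\sigma\rfloor$. If $\sigma<1000t^8$, then routing a single pair gives outcome 1. If some vertex has rank at least $\sigma$, then Corollary 4.2 gives outcome 1. We assume that neither case occurs.

**A path of high rank.** In a depth-first search tree of $G$, take a lowest vertex whose subtree has weight more than $w/2$. Let $L^*$ be the tree path from the root to that vertex. Every component of $G-L^*$ has weight at most $w/2$.

Suppose that $\mathrm{rk}(L^*)<2t\sigma=\beta w/5$. Then a minimiser in (1) gives outcome 2, exactly as in Lemma 4.3.

Otherwise, let $L$ be the shortest initial segment of $L^*$ with $\mathrm{rk}(L)\ge2t\sigma$. By subadditivity,
$$\mathrm{rk}(L)<(2t+1)\sigma\le\beta w/4.$$
Let $Y_0$ attain the minimum in (1) for $L$. Then
$$c(Y_0)\le\beta w/4\qquad\text{and}\qquad x(R(L,Y_0))\le w/4.\tag{4}$$

Take a flow attaining $\mathrm{rk}(L)$, and shorten its walks so that each meets $L$ only in its first vertex. Every vertex of $L$ emits less than $\sigma$. We can therefore partition $L$ into subpaths $L_1,\dots,L_t$, each emitting at least $\sigma$.

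**Making the sources integral.** Lay out the amounts emitted by the vertices of $L_i$ as consecutive left-open intervals on the real line, in the order of the path and starting at 0. For $a=1,\dots,m$, put a *mark* on the vertex whose interval contains $a$.

This mark sends one unit of flow. The unit first travels backwards along $L_i$ to the vertices whose intervals cover $(a-1,a]$, and then follows the corresponding share of their walks. The travel along $L_i$ adds at most 1 to the load of any vertex.

Thus the $m$ marks of $L_i$ send one unit each within $G-(L\setminus L_i)$. The loads are at most $2c$, and each vertex $v$ absorbs at most $\beta x(v)$.

**Linking the subpaths.** For $i<j$, let $G_{ij}:=G-(L\setminus(L_i\cup L_j))$. Compute a largest capacity-respecting family of paths in $G_{ij}$ from distinct marks of $L_i$ to distinct marks of $L_j$.

Suppose that this family has fewer than $m/4$ paths. By max-flow min-cut, there are a vertex set $Y_1$ and a set $M$ of marks with $c(Y_1)+|M|<m/4$ such that no path of $G_{ij}-Y_1$ joins a remaining mark of $L_i$ to a remaining mark of $L_j$. Let $R_i$ and $R_j$ be the sets reachable from these marks in $G_{ij}-Y_1$. They are disjoint unions of components of that graph.

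At least $m-|M|-2c(Y_1)\ge m/2$ units of the flow from the marks of $L_i$ are absorbed in $R_i$. The same holds for $j$. Therefore
$$x(R_i),\ x(R_j)\ \ge\ \frac{m}{2\beta}\ \ge\ \frac{w}{40t}.$$

Put $Y:=Y_0\cup Y_1$, so that $c(Y)\le\beta w$. By (4), a component of $G-Y$ that meets $L$ has weight at most $w/4$. A component that avoids $L$ is connected in $G_{ij}-Y_1$, so it avoids $R_i$ or $R_j$. This gives outcome 2.

**Forcing intersections.** We are left with a family $\mathcal L_{ij}$ of $\ell:=\lceil m/4\rceil$ such paths for all $i<j$. Each path of $\mathcal L_{ij}$ contains a subpath from $L_i$ to $L_j$ with no internal vertex on $L$.

Choose one path from each family, independently and uniformly at random. If the chosen paths were pairwise disjoint, they would form a $K_t$-minor together with $L_1,\dots,L_t$. So some two of them always intersect.

There are at most $t^4/8$ pairs of families. Hence, for two of the families, at least $8\ell^2/t^4$ pairs of paths intersect. These two families can be found by counting. Apply Lemma 5.1 to them with $D=t^4$, using the flow sent by the marks. It routes $\Omega(\sigma/t^8)=\Omega(\beta w/t^9)$ pairs with congestion 2. ∎

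## 6 Routing in $H$-minor-free graphs

We turn Theorem 5.2 into a cutter and apply Theorem 3.1.

*Proof of Theorem 1.1.* Let $f$ be an optimal fractional routing, with weights $x$ of total $w=2\,\mathsf{LP}>0$. Let $\alpha$ be as in Section 3 for $\varepsilon:=1/36$, and put $\beta:=\alpha/(60t)$. Then $\beta=2^{-O(t)}$ and $\alpha\le1/16$.

For a vertex set $C$, let $f_C$ consist of the paths of $f$ that lie inside $C$. Call $C$ *poor* if $2|f_C|<\frac78x(C)$.

**The cutter.** Given a connected set $C$, accept it if it is poor. Otherwise, start with $Y=\emptyset$. While $C-Y$ has a component $C'$ with $x(C')>x(C)/2$, apply Theorem 5.2 to $G[C']$ and $f_{C'}$. In outcome 1, store the routing and accept $C$. In outcome 2, add the returned set to $Y$. When no such component remains, return $Y$.

Consider the ends in $C'$ of paths that do not lie inside $C'$. Each such path leaves $C$ or meets $Y$. So, as long as $c(Y)\le\alpha x(C)$,
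$$2|f_{C'}|\ \ge\ x(C')-\frac{x(C)}8-2c(Y)\ \ge\ \frac{x(C)}4.\tag{5}$$

The successive components $C'$ are nested, and each iteration multiplies $|f_{C'}|$ by at most $1-\frac1{40t}$. Each iteration also adds at most $\beta x(C)$ to $c(Y)$. Hence (5) remains valid for the first $60t$ iterations, and it forces the loop to end within them.

The procedure is therefore an $\alpha$-cutter. Moreover, whenever it accepts a set $C$ that is not poor, (5) shows that it has routed $\Omega(\beta x(C)/t^9)$ pairs inside $C$.

**Counting the routed pairs.** Let $X$ be the set given by Theorem 3.1. We have $x(X)\le c(X)\le\varepsilon w$, and the components of $G-X$ that were not accepted have total weight at most $\varepsilon w$.

The paths of $f$ that meet $X$ contribute at most $2\varepsilon w$ to the weights. In a poor component, they contribute more than an eighth of the weight. So the poor components have total weight at most $16\varepsilon w$.

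The remaining components have total weight at least $(1-18\varepsilon)w=w/2$. They are pairwise disjoint, and each contains a stored routing. The union of these routings has congestion 2 and serves
$$\Omega(\beta w/t^9)=2^{-O(t)}\cdot\mathsf{LP}$$
pairs. ∎

*Proof of Theorem 1.2.* By Proposition 2.1, we can compute a tree-decomposition of $G$ of width $r\le\mathrm{poly}(t)\cdot k$. It restricts to every subgraph. Repeat the preceding proof with Lemma 4.3 in place of Theorem 5.2. This routes
$$\Omega\big(\beta w/(r+1)\big)=2^{-O(t)}\cdot\mathsf{LP}/k$$
pairs without congestion.

For the converse we use the example of [GVY97], and we may assume that $k$ is large. The grid minor yields a subcubic plane subgraph of $G$ consisting of $p=\Omega(k)$ disjoint rows and $p$ disjoint columns. Every row meets every column, and all their ends have degree one and lie on the outer face.

Let $s_1,\dots,s_p$ be the left ends of the rows, from bottom to top. Let $t_1,\dots,t_p$ be the top ends of the columns, from left to right. With unit capacities, each pair can send half a unit along its row and its column, so $\mathsf{LP}\ge p/2$.

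Any two pairs interleave on the outer face, so paths joining them share an internal vertex. As the graph is subcubic, they also share an edge. Only one pair can therefore be routed without congestion. ∎

*Proof of Theorem 1.4.* The capacities are bounded by the number of pairs, so $G^\bullet$ has polynomial size. Apart from the single use of Proposition 2.1, the proofs above solve one linear program and then perform polynomially many flow computations, submodular minimisations, and greedy steps. ∎
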